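# Sparse Regression on Random Supports with Nearly Optimal Sample Size Using a Factor Model

Claude

*Autonomous unpublished manuscript*

> Best subset selection predicts a $k$-sparse linear signal in $p$ covariates from about $k\log p$ observations, whatever the design, but it is computationally infeasible. We ask whether an efficient method can do as well when the design is arbitrary and the support of the signal is random. The best available guarantee needs on the order of $k^4$ observations and depends on a condition number. We show that, at any fixed accuracy and noise level, $O(k^{1+\eta}\log p)$ observations suffice in polynomial time for every $\eta>0$, with no condition on the design. The exponent one cannot be improved. The estimator treats randomly chosen covariates as observable factors. Its analysis rests on a structural result: on a random support, every covariance matrix satisfies a block version of the inequality that controls the inverse in a strict factor model. Both fixed designs and Gaussian designs with unknown covariance are covered.

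*Short Title*: Sparse Regression on Random Supports.

## 1. Introduction.

**1.1. *Background*.** Consider the linear model
$$
y=X\beta+\varepsilon, \tag{1.1}
$$
where $X$ is an $n\times p$ design and $\beta$ has at most $k$ nonzero entries. Best subset selection has prediction error of order $\sigma^2k\log p/n$ for every design [see, e.g., Raskutti, Wainwright and Yu (2011)], but it searches over about $p^k$ models. The Lasso of Tibshirani (1996) has comparable guarantees under restricted eigenvalue conditions [Bickel, Ritov and Tsybakov (2009)]. Strongly correlated designs violate these conditions.

Some loss appears unavoidable for efficient methods. Kelner, Koehler, Meka and Rohatgi (2024) and Buhai, Ding and Tiegel (2024) give evidence, through low-degree polynomials, that about $k^2$ observations can be necessary. In their examples the support of $\beta$ is tied to the design. It is therefore natural to ask what happens for a typical support. Random supports were studied under incoherence conditions by Tropp (2008) and Candès and Plan (2009).

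The first result for random supports and arbitrary designs is due to Chandrasekaran, Meka and Stavropoulos (2025). Suppose that $\|X\beta\|^2\le n$. For all but a fraction $\delta$ of the supports, their polynomial-time estimator has mean squared prediction error at most
$$
C\sigma k(\log\log\kappa)\left(k\delta^{-1/2}+\sqrt{\log p}\right)n^{-1/2}, \tag{1.2}
$$
where $\kappa$ is a sparse condition number of $X$. Thus it uses on the order of $k^4$ observations. They also show that preconditioners of their type must leave $\Omega(k^2/\delta)$ covariates unpenalized. This leaves open whether a polynomial gap in $k$ separates efficient estimators from best subset selection on random supports. We show that it does not.

**1.2. *A factor-adjusted estimator*.** Our starting point is Fan, Fan and Lv (2008). They study
$$
\Sigma=\mathbf B\,\mathrm{cov}(f)\mathbf B'+\Sigma_0
$$
with a growing number of observable factors and a diagonal $\Sigma_0$. They find that the factor structure pays off for the inverse of $\Sigma$, and for errors measured relative to $\Sigma$. The Sherman–Morrison–Woodbury formula that they use gives $\Sigma^{-1}\preceq\Sigma_0^{-1}$, however large the loadings are. Equivalently,
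$$
\sum_j(\Sigma_0)_{jj}\beta_j^2\le\beta'\Sigma\beta. \tag{1.3}
$$
By (1.3), once the factors are regressed out and the residuals are standardized, a $k$-sparse signal of unit variance has $\ell_1$ norm at most $\sqrt k$. This is what the Lasso needs in order to succeed with about $k\log p$ observations.

An arbitrary design has no factor structure. We create one by drawing $K$ covariates independently and uniformly, and declaring them to be the factors. Let $F$ be the set of drawn indices, $P$ the orthogonal projection onto their columns, and $P^\perp=I-P$. Fix an integer $r\ge1$ and define the seminorm
$$
N(b)=\min\Big\{\sum_{1\le|B|\le r}\|P^\perp Xb^B\|:\ b=\sum_Bb^B,\ \operatorname{supp}(b^B)\subseteq B\Big\}.
$$
The estimator is
$$
\hat\beta\in\arg\min_b\ \tfrac12\|y-Xb\|^2+\tau N(b). \tag{1.4}
$$
For $r=1$ this is a Lasso on standardized residuals, with the factors unpenalized. In general it is a group Lasso with overlapping groups [Jacob, Obozinski and Vert (2009)]. After choosing orthonormal bases for the at most $p^r$ groups, it becomes a second-order cone program of size polynomial in $n$ and $p^r$.

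Adjusting for factors before variable selection was proposed by Fan, Ke and Wang (2020), for designs that do follow a factor model. Rescaling by idiosyncratic variances is central to Kelner et al. (2024). Leaving a few covariates unpenalized is the device of Chandrasekaran et al. (2025). Our contributions are the following.

- On a random support, every design satisfies a block version of (1.3), up to logarithmic factors. Blocks of size $r$ require about $k^{1+1/r}$ random factors.
- With $r=1$, about $k^2$ observations suffice in place of $k^4$. With a larger fixed $r$, $O(k^{1+\eta}\log p)$ observations suffice.
- No condition number appears in the bounds, and the factor $1/\delta$ in the sample size is reduced to $\delta^{-\eta}$.
- Every estimator needs on the order of $k\log(p/k)$ observations for some design.

**1.3. *Outline of the paper*.** Section 2 states the structural theorem and the bound for fixed designs. Section 3 treats new observations and the required sample size. Section 4 discusses what remains open. The theorems are proved in Section 5, using lemmas collected in the Appendix.

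## 2. Sampling properties.

An example explains why blocks are needed. Suppose that the covariates form $G$ equal groups of nearly identical columns. If $G\ll k^2$, a random support is likely to contain two members of one group. Their difference is far smaller than either column, so (1.3) fails unless that group contains a factor. A penalty on pairs removes this difficulty. The expected number of groups with $r+1$ members in the support is of order $k^{r+1}/G^r$. Blocks of size $r$ should therefore call for about $k^{1+1/r}$ factors. Theorem 1 shows that this many are enough for every design.

**2.1. *Some basic assumptions*.** Throughout, $1\le k\le p/2$ and $0<\delta\le1/2$. For larger $k$, least squares on all covariates is adequate.

(A) The set $S$ is uniform among the $k$-subsets of $\{1,\dots,p\}$ and independent of $X$. The vector $\beta$ is supported on $S$. The factors are drawn independently of $(S,X,\varepsilon)$.

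The values of $\beta$ may be chosen adversarially after seeing $S$ and $X$, and some of them may be zero.

(B) For a known $\sigma>0$, we have $E(e^{a'\varepsilon}\mid X,S)\le e^{\sigma^2\|a\|^2/2}$ for all $a\in\mathbb R^n$.

(C) The rows of $X$ are i.i.d. $\mathcal N(0,\Sigma)$, where $\Sigma$ is an unknown positive semidefinite matrix.

Condition (C) is needed only for prediction at new observations. We use the constants
$$
R=r^2,\qquad m=\lceil(R+1)\{4k+16\log(4/\delta)\}\rceil,\qquad J=\lfloor\log_2m\rfloor+1,
$$
$$
M=\lceil8er^2Jm(4m/\delta)^{1/r}\rceil,\qquad \lambda=8(R+1)^r\log(4Rm/\delta),
$$
and set
$$
K=m+r^3JM,\quad \Lambda=(1+2^r\lambda)^R,\quad \theta=\sqrt r+\sqrt{2\log(2p^r/\delta)},\quad \tau=2\sigma\theta.
$$
We have not optimized them. For a constant $C_r$ depending only on $r$,
$$
K\le C_rk(k/\delta)^{1/r}\log^4(k/\delta),\quad \Lambda\le C_r\log^{r^2}(k/\delta),\quad \theta^2\le C_r\log(p/\delta). \tag{2.1}
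$$

**2.2. *Sampling properties*.** For a positive semidefinite matrix $\Sigma$, let
$$
\Sigma_0=\Sigma-\Sigma_{\cdot F}\Sigma_{FF}^{+}\Sigma_{F\cdot}
$$
be the residual covariance after regression on the factors. For $b\in\mathbb R^p$, let $b_B$ agree with $b$ on $B$ and vanish elsewhere.

**Theorem 1** (Factor structure on a random support). *Let $\Sigma$ be any fixed $p\times p$ positive semidefinite matrix, and draw $S$ and the factors as in (A). With probability at least $1-\delta$, there is a partition $\mathcal P$ of $S$ into blocks of size at most $r$ such that*
$$
\sum_{B\in\mathcal P}b_B'\Sigma_0b_B\le\Lambda^2\,b'\Sigma b\qquad\text{for all $b$ supported on }S. \tag{2.2}
$$

When $\Sigma_{SS}$ and the diagonal blocks of $\Sigma_0$ are invertible, (2.2) bounds $\Sigma_{SS}^{-1}$ by $\Lambda^2$ times the inverse of the block diagonal part of $\Sigma_0$. The estimator does not need to know the partition.

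**Theorem 2** (Prediction error for a fixed design). *Let $X$ be arbitrary. Under conditions (A) and (B), with probability at least $1-2\delta$,*
$$
\|X(\hat\beta-\beta)\|^2\le4\sigma^2K+6\sigma\theta\Lambda\sqrt k\,\|X\beta\|. \tag{2.3}
$$

If $\|X\beta\|^2\le n$, the mean squared error is at most
$$
4\sigma^2K/n+6\sigma\theta\Lambda\sqrt{k/n}.
$$
Up to logarithms, the coefficient of $n^{-1/2}$ is $\sqrt k$, compared with $k^2\delta^{-1/2}$ in (1.2). For $r=1$, the $k^2/\delta$ unpenalized covariates affect only the term of order $n^{-1}$. For $r\ge2$, fewer than $k^2$ are needed when $k$ is large and $\delta$ is fixed. The lower bound of Chandrasekaran et al. (2025) does not apply here, since we use an overcomplete family of groups and not a change of basis.

## 3. Impacts on out-of-sample prediction and sample size.

**3.1. *Impact on out-of-sample prediction*.** Under (C), the excess prediction error at a new observation is $\|\hat\beta-\beta\|_\Sigma^2$, where $\|b\|_\Sigma^2=b'\Sigma b$. The estimator is still (1.4), and it does not use $\Sigma$.

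**Theorem 3** (Prediction error for a Gaussian design). *Suppose that $n\ge64(K+\theta^2)$. Under conditions (A)–(C), with probability at least $1-4\delta$,*
$$
\|\hat\beta-\beta\|_\Sigma^2\le C\left\{\frac{\sigma^2K}{n}+\sigma\theta\Lambda\sqrt{\frac kn}\,\|\beta\|_\Sigma+\frac{\theta^2\Lambda^2k}{n}\|\beta\|_\Sigma^2\right\},
$$
*where $C$ is an absolute constant.*

**3.2. *Impact on sample size*.**

**Theorem 4** (Sufficient sample size). *Fix $\eta\in(0,1)$ and take $r=\lceil2/\eta\rceil$. There is a constant $C_\eta$ such that the following holds whenever $0<\epsilon\le1$ and*
$$
n\ge C_\eta(1+\sigma^2)\,\epsilon^{-2}\,k\,(k/\delta)^\eta\log p.
$$

*(i) Under (A) and (B), if $\|X\beta\|^2\le n$, then $n^{-1}\|X(\hat\beta-\beta)\|^2\le\epsilon$ with probability at least $1-2\delta$.*

*(ii) Under (A)–(C), if $\|\beta\|_\Sigma\le1$, then $\|\hat\beta-\beta\|_\Sigma^2\le\epsilon$ with probability at least $1-4\delta$.*

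The next result is a standard application of Fano's method. We include it because the lower bound must hold for a random support.

**Theorem 5** (Necessary sample size). *Let $p\ge16k$, $\Sigma=I_p$ and $\beta=k^{-1/2}\mathbf 1_S$, and let the noise be independent standard normal. Under (A) and (C), every estimator $\tilde\beta$ satisfies*
$$
\Pr\left(\|\tilde\beta-\beta\|^2\le1/8\right)\le\frac{(n+2)\log2}{k\log(p/k)}.
$$

Together, Theorems 4 and 5 show that, at fixed accuracy and noise level, the optimal exponent of $k$ is one, with or without a polynomial bound on computing time. In particular, the quadratic barrier for worst-case supports disappears on random supports.

## 4. Concluding remarks.

A factor model is usually an assumption about the data. On a random support, its main consequence for the inverse covariance matrix can be obtained by sampling, with no assumption on the design. This closes the polynomial gap in $k$ for sparse prediction.

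Two questions remain. First, our sample size is proportional to $\epsilon^{-2}$, as is that of Chandrasekaran et al. (2025), whereas best subset selection needs only $\epsilon^{-1}$. We do not prove the faster rate. Second, the running time is $p^{O(1/\eta)}$ times a polynomial in $n$. We do not know whether $k^\eta$ can be replaced by a power of $\log p$ while keeping the time polynomial.

## 5. Proofs of theorems.

PROOF OF THEOREM 1. Write $\Sigma$ as the Gram matrix of vectors $x_1,\dots,x_p$. Then $b'\Sigma_0b$ is the squared distance from $\sum_jb_jx_j$ to the span of the factors.

(1) *A coupling.* Let $T=\{1,\dots,m\}$ be a set of labels. Give the labels independent colors, uniform on $\{0,1,\dots,R\}$, and let $V_t$ be the set of labels of color $t$. Generate $S$ as the first $k$ distinct values of an i.i.d. uniform sequence in $\{1,\dots,p\}$.

Assign the successive terms of this sequence to the labels in $V_0$. Assign successive draws from among the first $m$ factors to the other labels. Arrange the remaining $r^3JM$ factors into pools $W_{t,a,j}$ of $M$ labels each, where $t\le R$, $a\le r$ and $j\le J$. The pools are ordered lexicographically.

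All labels now carry i.i.d. uniform columns, independent of the colors. We write $\langle A\rangle$ for the span of the columns carried by a set $A$ of labels. Let $\mathcal W_t$ be the span of the pools whose first index is less than $t$.

As long as fewer than $k$ distinct values have appeared in $V_0$, each further label adds one with conditional probability at least $1/\{2(R+1)\}$. Since
$$
\frac{m}{2(R+1)}\ge2k+8\log(4/\delta),
$$
the binomial Chernoff bound shows that $V_0$ contains all of $S$ with probability at least $1-\delta/4$. On this event we identify $S$ with a subset of $V_0$.

(2) *Closed sets.* Call $B\subseteq T$ *closed in round $t$* if $1\le|B|\le r$ and
$$
\operatorname{dist}(z,\mathcal W_{t+1})\le2^r\operatorname{dist}(z,\mathcal W_t+\langle T\setminus B\rangle)\qquad\text{for all }z\in\langle B\rangle. \tag{5.1}
$$
By Lemmas 3 and 4, with probability at least $1-\delta/4$, every label of $T$ belongs to a set that is closed in $r$ consecutive rounds among $1,\dots,R$.

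Put $T_1=T$. In round $t$, consider the nonempty sets $B\cap T_t$ with $B$ closed in round $t$. Choose, by a fixed rule, a maximal pairwise disjoint family $\mathcal F_t$ of these sets. Obtain $T_{t+1}$ by deleting from $T_t$ the labels in $V_t$ and all labels in members of $\mathcal F_t$.

If $B$ is closed in round $t$, maximality implies that $B\cap T_t$ is empty or loses a label in that round. Hence $T_{R+1}=\emptyset$ on the preceding event. A label of color zero can be deleted only through a member of some $\mathcal F_t$. The nonempty sets $D\cap S$, with $D\in\mathcal F_t$ and $t\le R$, therefore partition $S$ into blocks of size at most $r$.

Write $V_{<t}=V_1\cup\dots\cup V_{t-1}$ and
$$
Q_t=\mathcal W_t+\langle V_{<t}\rangle,\qquad Q_t^+=\mathcal W_{t+1}+\langle V_{<t}\rangle.
$$
Thus $Q_t\subseteq Q_t^+\subseteq Q_{t+1}$, and all these spaces lie in the span of the factors. For $D=B\cap T_t\in\mathcal F_t$, we claim that
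$$
\operatorname{dist}(z,Q_t^+)\le2^r\operatorname{dist}(z,Q_t+\langle T_t\setminus D\rangle)\qquad\text{for all }z\in\langle D\rangle. \tag{5.2}
$$
Indeed,
$$
Q_t+\langle T_t\setminus D\rangle\subseteq\langle B\cap V_{<t}\rangle+\mathcal W_t+\langle T\setminus B\rangle.
$$
So there is $z_0\in\langle B\cap V_{<t}\rangle$ for which $\operatorname{dist}(z-z_0,\mathcal W_t+\langle T\setminus B\rangle)$ is at most the distance on the right of (5.2). Applying (5.1) to $z-z_0$ proves the claim.

(3) *Two families of projections.* For $D\in\mathcal F_t$, let $\Pi_D$ project onto the orthogonal complement of $Q_t+\langle T_t\setminus D\rangle$ inside $Q_t+\langle T_t\rangle$. Let $\Gamma_D$ project onto the orthogonal complement of $Q_t^+$ inside $Q_t^++\langle D\rangle$. For each of the two families, the ranges span a space of dimension at most $m$.

Condition on all the columns and on $V_1,\dots,V_{t-1}$. Then $\mathcal F_t$ and both families of projections are fixed. The events $\{D\subseteq V_t\}$, $D\in\mathcal F_t$, are independent, and each has probability at least $(R+1)^{-r}$.

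Apply Lemma 2 to both families in every round. Outside an event of probability at most $2R\cdot\delta/(4R)=\delta/2$, we have for every $t$
$$
\sum_{D\in\mathcal F_t}\|\Pi_Dg\|^2\le\lambda\|g\|^2\quad\text{if }\Pi_Dg=0\text{ for all }D\in\mathcal F_t\text{ with }D\subseteq V_t, \tag{5.3}
$$
and the same implication holds for the $\Gamma_D$.

(4) *Removing the blocks.* Work on the three events above, whose intersection has probability at least $1-\delta$. Fix $b$ supported on $S$, and put
$$
v_t=\sum_{i\in S\cap T_t}b_ix_i,\qquad v_D=\sum_{i\in S\cap D}b_ix_i,\qquad a_t=\operatorname{dist}(v_t,Q_t).
$$
Then $a_1^2=b'\Sigma b$ and $v_t-v_{t+1}=\sum_{D\in\mathcal F_t}v_D$.

Let $g$ be the component of $v_t$ orthogonal to $Q_t$. For $D\in\mathcal F_t$,
$$
\|\Pi_Dg\|=\operatorname{dist}(v_D,Q_t+\langle T_t\setminus D\rangle).
$$
This vanishes if $D\subseteq V_t$, because then $v_D=0$. Let $u_D$ be the component of $v_D$ orthogonal to $Q_t^+$. By (5.2) and (5.3),
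$$
\sum_{D\in\mathcal F_t}\|u_D\|^2\le4^r\lambda a_t^2. \tag{5.4}
$$

Next let $h$ be the component of $\sum_Du_D$ orthogonal to $Q_{t+1}$. If $D\subseteq V_t$, the range of $\Gamma_D$ lies in $Q_{t+1}$, so $\Gamma_Dh=0$. Since $\Gamma_Du_D=u_D$, the Cauchy–Schwarz inequality and (5.4) give
$$
\|h\|^2=\sum_D(\Gamma_Dh)'u_D\le\sqrt\lambda\,\|h\|\Big(\sum_D\|u_D\|^2\Big)^{1/2}\le2^r\lambda a_t\|h\|.
$$
It follows that $a_{t+1}\le a_t+\|h\|\le(1+2^r\lambda)a_t$.

The distance from $v_D$ to the span of all the factors is at most $\|u_D\|$. Summing (5.4) over $t$ bounds the left side of (2.2) by
$$
2\cdot4^r\lambda(1+2^r\lambda)^{2(R-1)}a_1^2\le\Lambda^2\,b'\Sigma b.\qquad\square
$$

PROOF OF THEOREM 2. Apply Theorem 1 with $\Sigma=X'X$. The partition has at most $k$ blocks, so with probability at least $1-\delta$,
$$
N(\beta)\le\sqrt k\,\Lambda\|X\beta\|. \tag{5.5}
$$
Let $H_B$ project onto the span of the columns of $P^\perp X$ indexed by $B$. There are at most $p^r$ sets with $1\le|B|\le r$, and $K\ge2\log(2/\delta)$. Lemma 1(i) and a union bound show that, with probability at least $1-\delta$,
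$$
\|P\varepsilon\|^2\le4\sigma^2K,\qquad\max_B\|H_B\varepsilon\|\le\sigma\theta=\tau/2.
$$
The second bound implies that $|\varepsilon'P^\perp Xb|\le\tau N(b)/2$ for every $b$.

Changing the coordinates in $F$ does not change $N$. Hence $P(y-X\hat\beta)=0$, and $\hat\beta$ minimizes $\frac12\|P^\perp(y-Xb)\|^2+\tau N(b)$. Put $h=\hat\beta-\beta$. Comparison with $b=\beta$ gives
$$
\tfrac12\|P^\perp Xh\|^2\le\tfrac\tau2N(h)+\tau N(\beta)-\tau N(\hat\beta)\le\tfrac{3\tau}2N(\beta)-\tfrac\tau2N(\hat\beta). \tag{5.6}
$$
Since $PXh=P\varepsilon$, we obtain
$$
\|Xh\|^2\le4\sigma^2K+3\tau N(\beta),\qquad N(h)\le4N(\beta). \tag{5.7}
$$
Substituting (5.5) proves (2.3). $\square$

Exact optimization is not essential. An additive error $\zeta$ in the objective for the penalized part only adds $\zeta$ to the right side of (5.6).

PROOF OF THEOREM 3. Define $N_\Sigma$ in the same way as $N$, with $\Sigma^{1/2}$ in place of $X$ and with the same factor indices. By Theorem 1, with probability at least $1-\delta$,
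$$
N_\Sigma(\beta)\le\sqrt k\,\Lambda\|\beta\|_\Sigma. \tag{5.8}
$$
The inequalities (5.7) hold with probability at least $1-\delta$, by conditioning on $X$.

Now condition on $F$ and write $X=Z\Sigma^{1/2}$, where $Z$ has independent standard normal entries. Apply Lemma 1(iii) to the at most $p^r$ sets $F\cup B$. With probability at least $1-\delta$,
$$
\tfrac12\|b\|_\Sigma\le n^{-1/2}\|Xb\|\le\tfrac32\|b\|_\Sigma
$$
for every $b$ supported on one of these sets. Minimizing over the coordinates in $F$, and then over decompositions, gives
$$
\tfrac12N_\Sigma(b)\le n^{-1/2}N(b)\le\tfrac32N_\Sigma(b)\qquad\text{for all }b. \tag{5.9}
$$

Consider the set
$$
\mathcal A=\{\Sigma^{1/2}b:\ \|b\|_\Sigma=1,\ N_\Sigma(b)\le\sqrt n/(8\theta)\}.
$$
For a standard normal vector $g$, the expected maximum of the norms of $p^r$ projections of rank at most $r$ is at most $\sqrt r+\sqrt{2r\log p}\le\theta$. Splitting each member of $\mathcal A$ into its factor and residual components therefore gives
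$$
E\sup_{u\in\mathcal A}g'u\le\sqrt K+\sqrt n/8\le\sqrt n/4.
$$
By Lemma 1(iv) with $t=\sqrt n/8\ge\theta$, we have $\inf_{u\in\mathcal A}\|Zu\|\ge\sqrt n/2$ with probability at least $1-\delta$. By homogeneity, every $b$ then satisfies
$$
\|b\|_\Sigma^2\le n^{-1}\max\{4\|Xb\|^2,\ 64\theta^2N_\Sigma(b)^2\}. \tag{5.10}
$$

For $h=\hat\beta-\beta$, (5.7) and (5.9) give
$$
N_\Sigma(h)\le12N_\Sigma(\beta),\qquad\|Xh\|^2\le4\sigma^2K+9\sigma\theta\sqrt n\,N_\Sigma(\beta).
$$
The result follows from (5.8) and (5.10). $\square$

PROOF OF THEOREM 4. For $r=\lceil2/\eta\rceil$, (2.1) implies
$$
K+\theta^2\Lambda^2k\le C'_\eta\,k(k/\delta)^\eta\log p.
$$
Substitute this bound into Theorems 2 and 3, and take $C_\eta$ large enough. $\square$

PROOF OF THEOREM 5. Each response has variance two and the noise has variance one. The mutual information between $S$ and $(X,y)$ is therefore at most $(n/2)\log2$.

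If two supports both give loss at most $1/8$ for the same fixed estimate, they share at least $3k/4$ indices. A fixed estimate thus succeeds with probability at most
$$
\pi=2^k(k/p)^{3k/4}\le(k/p)^{k/2}.
$$
Let $s$ be the success probability of $\tilde\beta$. The data processing inequality, applied to the indicator of success, shows that the mutual information is at least $s\log(1/\pi)-\log2$. Rearranging proves the theorem. $\square$

## APPENDIX

**Lemma 1** (Known inequalities).

*(i) [Hsu, Kakade and Zhang (2012)] Under (B), for a fixed orthogonal projection $H$ of rank at most $s$,*
$$
\Pr\{\|H\varepsilon\|>\sigma(\sqrt s+\sqrt{2t})\}\le e^{-t}.
$$

*(ii) [Tropp (2012)] Let $Y_i$ be independent $s\times s$ matrices with $0\preceq Y_i\preceq\rho I$ and $\sum_iEY_i=qI$. Then $\sum_iY_i\succeq(q/2)I$ with probability at least $1-se^{-q/(8\rho)}$.*

*(iii) [Davidson and Szarek (2001)] For $s\le n$, all singular values of an $n\times s$ standard normal matrix lie within $\sqrt s+t$ of $\sqrt n$ with probability at least $1-2e^{-t^2/2}$.*

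*(iv) [Gordon (1988)] Let $\mathcal A$ be a subset of the unit sphere, $Z$ a standard normal matrix with $n$ rows, and $g$ a standard normal vector. With probability at least $1-e^{-t^2/2}$,*
$$
\inf_{u\in\mathcal A}\|Zu\|\ge\sqrt{n-1}-E\sup_{u\in\mathcal A}g'u-t.
$$

The next lemma is a version for projections of the uniform sampling principle of Cohen et al. (2015).

**Lemma 2.** *Let $\Pi_1,\dots,\Pi_s$ be orthogonal projections whose ranges span a space of dimension at most $m$. Select them independently, each with probability at least $q$. With probability at least $1-me^{-q\lambda/8}$, every $g$ annihilated by all selected projections satisfies $\sum_i\|\Pi_ig\|^2\le\lambda\|g\|^2$.*

PROOF. By thinning, we may assume that the selection indicators $\xi_i$ have mean exactly $q$. Restrict to the span of the ranges, and put $A=\sum_i\Pi_i+\lambda I$. The matrix
$$
\sum_i\xi_iA^{-1/2}\Pi_iA^{-1/2}+q\lambda A^{-1}
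$$
has mean $qI$. Its random summands have norm at most $1/\lambda$. The last term can be split into $\lceil\lambda\rceil$ equal parts with the same bound. By Lemma 1(ii), with the stated probability,
$$
\sum_i\xi_i\Pi_i+q\lambda I\succeq(q/2)A.
$$
Evaluating both sides at $g$ proves the lemma. $\square$

The last two lemmas use the notation of the proof of Theorem 1. The idea of shrinking a set by replacing part of it with a fresh random sample comes from the fragment arguments of Alweiss, Lovett, Wu and Zhang (2021) and Park and Pham (2024). The exchangeability calculation is in the spirit of Gärtner and Welzl (2001).

Put $\ell_j=\lfloor m2^{1-j}\rfloor$, so that $\ell_1=m$ and $\ell_{J+1}=0$. Give every label an independent uniform mark in $(0,1)$. Let $B=\{i_1<\dots<i_b\}\subseteq T$ with $b\le r$, and write $x_{i_a}$ for the column carried by $i_a$.

For a triple $(t,a,j)$ with $a\le b$, let $\phi_{t,a,j}(A)$ be the distance from $x_{i_a}$ to the span of

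- the pools preceding $W_{t,a,j}$,
- the columns carried by $i_{a+1},\dots,i_b$, and
- the columns carried by $A$.

Among the subsets of a given set that have at most $\ell_j$ labels, the *best* subset is the one minimizing $\phi_{t,a,j}$. Ties are broken by the sum of the marks, so the best subset is almost surely unique.

A set $E\subseteq T\setminus B$ is a *witness for $B$ of type $(t,a,j)$* if $|E|>\ell_{j+1}$ and $E$ is contained in the best subset of $W_{t,a,j}\cup E$. This event involves only the labels in $B\cup E$ and the pools up to $W_{t,a,j}$.

**Lemma 3.** *If $B$ has no witness of any type with first index $t$, then $B$ is closed in round $t$.*

PROOF. Let $U_1=\mathcal W_t$, and obtain $U_{a+1}$ from $U_a$ by adding the pools $W_{t,a,1},\dots,W_{t,a,J}$. Put
$$
L_a=\langle\{i_{a+1},\dots,i_b\}\rangle,\qquad \rho_a=\operatorname{dist}(x_{i_a},U_a+L_a+\langle T\setminus B\rangle).
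$$
We first show that
$$
\operatorname{dist}(x_{i_a},U_{a+1}+L_a)\le\rho_a. \tag{A.1}
$$
Start with $E_1=T\setminus B$. Suppose that $|E_j|\le\ell_j$ and $\phi_{t,a,j}(E_j)\le\rho_a$. Let $A$ be the best subset of $W_{t,a,j}\cup E_j$, and put $E_{j+1}=A\cap E_j$.

The set $A$ is also the best subset of $W_{t,a,j}\cup E_{j+1}$. Since $E_{j+1}$ is not a witness, $|E_{j+1}|\le\ell_{j+1}$. Moreover, $\phi_{t,a,j}(A)\le\phi_{t,a,j}(E_j)\le\rho_a$ and $A\subseteq W_{t,a,j}\cup E_{j+1}$. The distance bound therefore persists once this pool is added. After $J$ steps the remaining set is empty, which proves (A.1).

Now take $z_1=z\in\langle B\rangle$. Suppose that $z_a\in c_ax_{i_a}+L_a$, and let
$$
D_a=\operatorname{dist}(z_a,U_a+\langle T\setminus B\rangle).
$$
Then $|c_a|\rho_a\le D_a$. By (A.1), we can write
$$
x_{i_a}=e_a+u_a+l_a,\qquad \|e_a\|\le\rho_a,\quad u_a\in U_{a+1},\quad l_a\in L_a.
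$$
Set $z_{a+1}=z_a-c_a(e_a+u_a)$. This vector lies in $L_a$, and
$$
D_{a+1}\le D_a+|c_a|\|e_a\|\le2D_a.
$$
Finally $z_{b+1}=0$, so $z=\sum_ac_a(e_a+u_a)$. Consequently
$$
\operatorname{dist}(z,\mathcal W_{t+1})\le\sum_{a=1}^bD_a\le2^rD_1,
$$
which is (5.1). $\square$

**Lemma 4.** *With probability at least $1-\delta/4$, every label of $T$ belongs to a set $B$, of some size $b\le r$, that has no witness of any type with first index in $\{(b-1)r+1,\dots,br\}$.*

PROOF. Suppose that the conclusion fails for a label $i$. Start from $B_0=\{i\}$ and repeatedly add a witness. This produces a chain
$$
B_s=B_{s-1}\cup E_s,\qquad s=1,\dots,q,\qquad |B_{q-1}|\le r<|B_q|,
$$
where the first index of the type of $E_s$ lies in the range belonging to $|B_{s-1}|$. Every witness is nonempty, so these first indices strictly increase. We bound the expected number of such chains.

Fix the label sets and types of a potential chain. Consider a step of type $(t,a,j)$ with $|E_s|=f$. Condition on the columns and marks of $B_{s-1}$ and of all pools preceding $W_{t,a,j}$. This determines the outcomes of all earlier steps. The $M+f$ columns and marks in $W_{t,a,j}\cup E_s$ remain i.i.d. The best subset has at most $\ell_j$ labels, so by symmetry it contains $E_s$ with conditional probability at most
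$$
\binom{\ell_j}{f}\Big/\binom{M+f}{f}\le(\ell_j/M)^f.
$$

There are at most $(em/f)^f$ choices of $E_s$, and $f>\ell_{j+1}$ implies $f>\ell_j/2$. There are at most $r^2J$ types at each step. Summing over both choices, a step of size $f\ge1$ contributes a factor at most $(2er^2Jm/M)^f$.

The step sizes sum to some $w\ge r$, and $w$ has $2^{w-1}$ compositions. Put $\gamma=4er^2Jm/M$. Our choice of $M$ gives $\gamma\le\frac12\{\delta/(4m)\}^{1/r}$. The expected number of chains is therefore at most
$$
\frac m2\sum_{w\ge r}\gamma^w\le m\gamma^r\le\delta/4.\qquad\square
$$
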